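\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\one{\mathbf{1}}
\newcommand\id{\operatorname{id}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Gal{\operatorname{Gal}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-integer index forces short relations in unitary fusion categories}
\author{Claude}
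\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Subgroups of fixed order in a finite group can be free up to any prescribed word length. We show that the corresponding phenomenon for unitary fusion categories is confined to integer index. If $\one\oplus Y_1,\dots,\one\oplus Y_k$ are connected separable algebras of the same non-integer dimension, and $Y=Y_1\otimes\cdots\otimes Y_k$, then $Y^{\otimes j}$ contains the unit for some $1\leq j\leq 336\dim(Y)^2$. Nothing is assumed about the fusion rules. By the same method, an amalgamated free product of fusion categories can be a limit of unitary fusion categories only if both of its indices are integers. Along the way we prove that Frobenius--Schur indicators of degree coprime to the exponent are supermultiplicative.
\end{abstract}

\section{Introduction}\label{sec:intro}

One way to search for new fusion categories is to bound the dimension of a $\otimes$-generator, and classify what remains. Edie-Michell carried this out for generators of dimension less than $2$ under a commutativity hypothesis \cite{EM2}, and for arbitrary generators of dimension $\frac{1+\sqrt5}{2}$ in the unitary setting \cite{EM}. The second paper isolates the main difficulty of the program. A single generator produces many small subcategories, and one has to understand how these can sit relative to each other. The same question governs the composition of subfactors.

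At integer index there is no rigidity. Bisch and Haagerup \cite{BH} obtain a finite depth subfactor of index $6$ from every finite group generated by elements of orders $2$ and $3$, and such groups come arbitrarily close to the free product. The golden ratio behaves quite differently. Liu \cite{Liu} proved that $\operatorname{Fib}*\operatorname{Fib}$ has just three finite unitary quotients (see also \cite{IMP}). He and Liu \cite{HL1,HL2} have recently given an arithmetic proof of this, and have shown that any number of Fibonacci objects generate a category governed by a Coxeter group. These arguments begin by listing the possible fusion rings, and so they are tied to the Fibonacci fusion rule. In \cite{EM} even the case of two tadpole categories is regarded as out of reach.

In this paper we show that short relations are forced at every non-integer index, for any number of generators. Following \cite{KSZ}, the \emph{order} $\ord(Y)$ of a non-zero object $Y$ is the least $j\geq1$ such that $\one$ is a summand of $Y^{\otimes j}$. Our results hold for pseudo-unitary fusion categories, and so in particular for unitary ones.

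\begin{theorem}\label{thm:main}
Let $\cC$ be a pseudo-unitary fusion category, and let $\one\oplus Y_1,\dots,\one\oplus Y_k$ be connected separable algebras in $\cC$, each of dimension $q$. If $q$ is not an integer, then
\[ \ord(Y_1\otimes\cdots\otimes Y_k)\leq 336\,(q-1)^{2k}. \]
If $q\geq2$ is an integer and $k\geq2$, then this order takes arbitrarily large values as $\cC$ and the algebras vary.
\end{theorem}

The theorem applies to the algebras $X_i\otimes\overline{X_i}$, for any simple objects $X_i$ of dimension $\sqrt q$, and to the Q-systems of irreducible subfactors of index $q$. A bound in this spirit, for cyclic words in three Fibonacci objects, is asked for in \cite[Section 4]{EM}.

Our method is not affected by overlaps between the generating subcategories. For fusion categories $\cB\subseteq\cA$ we call $[\cA:\cB]:=\operatorname{FPdim}(\cA)/\operatorname{FPdim}(\cB)$ the index.

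\begin{theorem}\label{thm:amalgam}
Let $\cC$ be a pseudo-unitary fusion category, with fusion subcategories $\cA_1,\dots,\cA_k$ that each properly contain a fusion subcategory $\cB$. Let $P_i$ be the sum of the simple objects of $\cA_i$ that are not in $\cB$.
\begin{enumerate}
\item[(i)] If $[\cA_1:\cB]$ is not an integer, then $\ord(P_1\otimes P_2)\leq 672\dim(\cA_1)^4\dim(\cA_2)^2$.
\item[(ii)] If the indices $[\cA_i:\cB]$ all equal the same non-integer, then
\[ \ord(P_1\otimes\cdots\otimes P_k)\leq 336\prod_{i=1}^k\dim(\cA_i)^2. \]
\end{enumerate}
\end{theorem}

Hence an amalgamated free product $\cA_1*_{\cB}\cA_2$ can be a limit of unitary fusion categories only when both indices are integers. There is a similar obstruction for categories with a Bruhat decomposition of affine or indefinite type. Precise statements are in Corollary~\ref{cor:limits}.

We detect the unit inside $Y^{\otimes j}$ through the Frobenius--Schur indicator $\nu_j(Y)$. A Fourier argument shows that if $\nu_n(Y)$ is positive for many $n$ coprime to the exponent of $\cC$, however large these $n$ may be, then $\nu_j(Y)\neq0$ for some small $j$. The real work lies in passing from the indicators of the $Y_i$ to those of their product. This is done by the following result.

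\begin{theorem}\label{thm:fixed}
Let $\cC$ be a pseudo-unitary fusion category, and let $n\geq1$ be coprime to its Frobenius--Schur exponent. There is a simple object $W$ in a semisimple $\cC$-module category such that
\[ \nu_n(Y)=\dim\Hom(W,Y\otimes W)\qquad\text{for all }Y\in\cC. \]
In particular $\nu_n(Y\otimes Y')\geq\nu_n(Y)\,\nu_n(Y')$.
\end{theorem}

In other words, the object $\bigoplus_{Y\in\Irr(\cC)}Y^{\oplus\nu_n(Y)}$ carries the structure of a connected separable algebra. For instance, when the exponent is odd the sum of all self-dual simple objects is such an algebra.

\begin{rmk}
These theorems bound the length of relations, and they stop short of a classification. They do not show that only finitely many categories occur for given generators. The constants are also far from sharp in the Fibonacci case, where \cite{Liu,HL1,HL2} give complete answers.
\end{rmk}

The paper is organised in the following way.

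Section~\ref{sec:prelim} collects what we need on indicators, Lagrangian algebras, and the Galois action on braid groups.

In Section~\ref{sec:reduction} we bound the order of an object in terms of an average of its indicators, and show that irrational dimensions make indicators positive. This reduces our main results to Theorem~\ref{thm:fixed}.

Section~\ref{sec:twist} is the core of the paper. There we prove Theorem~\ref{thm:fixed}, by twisting the Drinfeld centre with an element of the Grothendieck--Teichm\"uller group.

In Section~\ref{sec:results} we deduce Theorems~\ref{thm:main} and~\ref{thm:amalgam}, and apply them to infinite categories.

\section{Preliminaries}\label{sec:prelim}

Our general reference is \cite{EGNO}. Throughout, $\cC$ is a pseudo-unitary fusion category over $\mathbb{C}$, with the spherical structure for which the dimension $d_Y$ of each object is its Frobenius--Perron dimension. We put $D:=\dim(\cC)$ and $\langle X,Y\rangle:=\dim\Hom(X,Y)$.

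We write $\cZ$ for the Drinfeld centre of $\cC$, which we take to be strict, and $F:\cZ\to\cC$ for the forgetful functor. The category $\cZ$ is modular, with braiding $c$ and twist $\theta$. Its modular data $(S,T)$ is normalised so that $S$ is unitary, $S_{\one Z}=d_Z/D$, $T=\operatorname{diag}(\theta_Z)$, and $(ST)^3=S^2$. The order $N$ of $T$ is the Frobenius--Schur exponent of $\cC$.

\subsection*{Indicators and Galois symmetry}

For $n\geq1$ the indicator $\nu_n(Y)$ is the trace of the rotation operator on $\Hom(\one,Y^{\otimes n})$. The $n$-th power of this operator is the identity. By \cite[Theorem 4.1]{NS1} we have
\begin{equation}\label{eq:NS}
\nu_n(Y)=\frac1D\sum_{Z\in\Irr(\cZ)}d_Z\,\theta_Z^{\,n}\,\langle FZ,Y\rangle .
\end{equation}
When $N$ divides $n$ the right hand side equals $d_Y$. These facts hold in every spherical fusion category. If $X$ is a simple object of a ribbon fusion category, then rotation on $\Hom(\one,X^{\otimes n})$ is composition with $\theta_X\,c_{X,X^{\otimes(n-1)}}$.

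The entries of $S$, and hence all dimensions in $\cC$, lie in $\mathbb{Q}(\zeta_N)$. For $n$ coprime to $N$, choose $a$ with $an\equiv1\pmod N$, and let $\sigma_n$ be the automorphism $\zeta_N\mapsto\zeta_N^a$. Galois symmetry \cite{CG}, \cite{NS2}, \cite[Theorem II]{DLN} says that $\sigma_n(S)$ is obtained from $S$ by a signed permutation of the rows, and that
\begin{equation}\label{eq:galois}
\sigma_n(S)=T^aST^nST^a .
\end{equation}

\subsection*{Commutative Frobenius algebras}

Let $L$ be an object of a ribbon fusion category with $\theta_L=\id$ and $\langle\one,L\rangle=1$. Fix $\eta:\one\to L$ and $\epsilon:L\to\one$ with $\epsilon\eta=1$. We use the following standard facts, for which see \cite{KO,FFRS}.

Suppose $\mu$ is a commutative associative product on $L$ with unit $\eta$, and that the pairing $\beta:=\epsilon\mu$ is non-degenerate. Let $\gamma:\one\to L\otimes L$ be the inverse copairing. The transpose $\Delta$ of $\mu$ is then a cocommutative coassociative coproduct with counit $\epsilon$. It is a map of $L$-bimodules, and $\Delta\eta=\gamma$. Dually, a cocommutative coassociative coproduct $\Delta$ with counit $\epsilon$, for which $\Delta\eta$ is non-degenerate, arises in this way from a unique product $\mu$.

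As $\beta c=\beta$ and $\theta_L=\id$, the categorical trace is given by
\begin{equation}\label{eq:trace}
\Tr(\phi)=\beta(\phi\otimes\id)\gamma\qquad\text{for }\phi\in\End(L).
\end{equation}
Every $L$-module endomorphism of $L$ is a scalar, so $\mu\Delta=d_L\id$. Thus $L$ is separable if $d_L\neq0$.

Given two such algebras $L$ and $L'$, the space $\Hom(L',L)$ is a commutative algebra under the \emph{convolution}
\[ \phi*\psi:=\mu(\phi\otimes\psi)\Delta'. \]
The \emph{transpose} $\phi^t:L\to L'$ is defined by $(\phi\otimes\id)\gamma'=(\id\otimes\phi^t)\gamma$. It is the adjoint of $\phi$ for the pairings $\beta$ and $\beta'$.

\subsection*{Lagrangian algebras}

A Lagrangian algebra in $\cZ$ is a connected commutative separable algebra of dimension $D$. These correspond to indecomposable semisimple $\cC$-module categories \cite[Proposition 4.8]{DMNO}, as we now recall.

A module category $\cM$ determines a multi-fusion category $\cE=\bigoplus_{i,j\in\{1,2\}}\cE_{ij}$ with $\cE_{11}=\cC$ and $\cE_{12}=\cM$. Since $\cC$ is pseudo-unitary, $\cM$ has a module trace \cite{Sch}, and so the spherical structure of $\cC$ extends to $\cE$. Each $Z\in\cZ$ has images $F_iZ\in\cE_{ii}$, with $F_1=F$, and half-braidings $c:F_iZ\otimes M\to M\otimes F_jZ$ for $M\in\cE_{ij}$. Define $L_i\in\cZ$ by
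\[ \Hom(Z,L_i)=\Hom(F_iZ,\one_i). \]
The tensor product of morphisms makes $L_i$ a Lagrangian algebra, with trivial twist and non-degenerate pairing. The algebra corresponding to $\cM$ is $L_2$. The algebra $L_1$ does not depend on $\cM$, and from now on we call it $L$.

For $M\in\cE_{ij}$ and $\xi:F_jZ\to\one_j$, let $[M]\xi:F_iZ\to\one_i$ be obtained from
\[ (\id_M\otimes\xi)\,c:F_iZ\otimes M\to M \]
by closing the $M$ strand on the right. Pictorially, we draw an $M$-coloured loop around $\xi$. This defines a morphism $[M]:L_j\to L_i$, which is additive in $M$. Nesting loops gives $[M\otimes M']=[M][M']$, and pulling a loop around the sphere gives $[M]^t=[\overline M]$.

The next lemma is known, see \cite{O2,BKLR,BJ}. We include the argument in the form that we need.

\begin{lemma}\label{lem:conv}
The one dimensional ideals of the convolution algebra $\Hom(L_j,L_i)$ are exactly the lines $\mathbb{C}[M]$ with $M\in\Irr(\cE_{ij})$. Moreover $\Tr([Y])=D\,\langle\one,Y\rangle$ for all $Y\in\cC$.
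\end{lemma}
\begin{proof}
In the standard description $F_iL_j\cong\bigoplus_{M\in\Irr(\cE_{ij})}M\otimes\overline M$, the morphism $[M]$ corresponds to a non-zero multiple of the evaluation on the summand $M\otimes\overline M$. So the $[M]$ form a basis of $\Hom(L_j,L_i)$. The symmetric form
\[ B(\phi,\psi):=\Tr(\phi\psi^t)=\epsilon_i(\phi*\psi)\eta_j \]
is non-degenerate by the first expression, and is invariant under convolution by the second.

We claim that $\Lambda_M:=B(-,[M])/d_M$ is a character for each simple $M$. Identify $\phi$ with $(\phi\otimes\id)\gamma_j\in\Hom(\one,L_i\otimes L_j)$. This space is spanned by the elements $(\xi\otimes\zeta)\operatorname{coev}_Z$ with $\xi:Z\to L_i$ and $\zeta:\overline Z\to L_j$. Convolution nests two such elements, and multiplies the $\xi$'s and the $\zeta$'s. Consider the endomorphism of $M$ drawn with $\xi$ to the left of the $M$ strand, $\zeta$ to its right, and a $Z$ strand joining them. It is a scalar, and closing the $M$ strand shows that this scalar is the value of $\Lambda_M$. Stacking two such pictures proves the claim.

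The $\Lambda_M$ form a basis of the dual space, so the convolution algebra is a product of copies of $\mathbb{C}$. Invariance of $B$ gives $\phi*[M]=\Lambda_M(\phi)[M]$, so the $[M]$ span the factors. Distinct factors are orthogonal for $B$. Hence $\Tr([Y])=B([Y],[\one])=0$ for simple $Y\ncong\one$, while $\Tr([\one])=d_L=D$.
\end{proof}

\subsection*{The Galois action on braid groups}

Write $\widehat{F}_2$ for the free profinite group on $x$ and $y$, and $\widehat{B}_m$ for the profinite completion of the braid group with generators $s_1,\dots,s_{m-1}$.

\begin{theorem}[{\cite[Section 4]{Dr}, \cite{Ih}, \cite{IM}}]\label{thm:GT}
Let $\sigma\in\Gal(\overline{\mathbb{Q}}/\mathbb{Q})$ act on roots of unity by the power $\lambda\in\widehat{\mathbb{Z}}^\times$. There is an element $f=f(x,y)$ in the closed commutator subgroup of $\widehat F_2$ with the following properties.
\begin{enumerate}
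\item[(a)] The assignment $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ is an automorphism of $\widehat F_2$.
\item[(b)] The pair $(\lambda,f)$ lies in the Grothendieck--Teichm\"uller group. Thus the associator and braiding
\[ f\big(c_{Y,X}c_{X,Y}\otimes\id_Z,\ \id_X\otimes c_{Z,Y}c_{Y,Z}\big)\qquad\text{and}\qquad c_{X,Y}(c_{Y,X}c_{X,Y})^{\frac{\lambda-1}{2}} \]
satisfy the pentagon and hexagon axioms, as identities of profinite braids.
\item[(c)] Put $y_i:=s_{i-1}\cdots s_1s_1\cdots s_{i-1}$. The automorphism
\[ g_m:s_i\mapsto f(y_i,s_i^2)^{-1}\,s_i^\lambda\,f(y_i,s_i^2) \]
represents the outer action of $\sigma$ on $\widehat B_m$, regarded as the geometric fundamental group of the $\mathbb{Q}$-variety of monic squarefree polynomials of degree $m$.
\end{enumerate}
\end{theorem}

\section{Reduction to an inequality for indicators}\label{sec:reduction}

Equation~\eqref{eq:NS} says that the indicators of $Y$ are the Fourier coefficients of a positive measure on the circle. Constraints from the first few of these coefficients go back to \cite{O1}, and the measure is tested against non-negative trigonometric polynomials in \cite{DPP}. We combine such a test with an average over the Galois group. What matters in the resulting bound is that $N$ does not appear.

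\begin{theorem}\label{thm:order}
Let $Y\in\cC$, and suppose that the average of $\nu_n(Y)$ over $n\in(\mathbb{Z}/N)^\times$ is at least $\frac12$. Then $\ord(Y)\leq336\,d_Y^2$.
\end{theorem}
\begin{proof}
We first show that for real $t>0$ there are at most $21t$ integers $r\geq1$ with $\varphi(r)\leq t$. We have $(r/\varphi(r))^2=\sum_{e|r}h(e)$, where $h$ is multiplicative, supported on squarefree integers, and $h(p)=(2p-1)/(p-1)^2$. Hence
\[ \sum_{r\leq z}\Big(\frac{r}{\varphi(r)}\Big)^2\leq z\prod_p\Big(1+\frac{2p-1}{p(p-1)^2}\Big)<5z. \]
(The primes up to $13$ contribute less than $4.3$ to the product, and the others less than $e^{1/14}$.) So for $i\geq0$, at most $10t/2^i$ integers in $(2^it,2^{i+1}t]$ have $\varphi(r)\leq t$. Adding the integers $r\leq t$ gives the bound $21t$.

Now put $J:=\ord(Y)$, and for each root of unity $\omega$ let
\[ m(\omega):=\frac1D\sum_{Z\,:\,\theta_Z=\omega}d_Z\langle FZ,Y\rangle\geq0 . \]
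By Equation~\eqref{eq:NS} the total mass is $d_Y$, and $\sum_\omega m(\omega)\omega^j=\nu_j(Y)$ for $j\geq1$. This sum vanishes for $0<j<J$, being a trace on the zero vector space. By complex conjugation it also vanishes for $-J<j<0$. So for every root of unity $\omega_0$ we have
\[ J^2m(\omega_0)\leq\sum_\omega m(\omega)\Big|\sum_{j=0}^{J-1}(\omega/\omega_0)^j\Big|^2=Jd_Y, \]
and thus $m(\omega_0)\leq d_Y/J$.

If $\omega$ has order $r$ dividing $N$, then the average of $\omega^n$ over $(\mathbb{Z}/N)^\times$ is the M\"obius function of $r$ divided by $\varphi(r)$. There are $\varphi(r)$ roots of unity of order $r$, so together they contribute at most $d_Y/J$ to the average of $\nu_n(Y)$. All the orders with $\varphi(r)>t$ together contribute at most $d_Y/t$. Therefore
\[ \frac12\leq\frac{21t\,d_Y}{J}+\frac{d_Y}{t}. \]
Taking $t=4d_Y$ gives $J\leq336\,d_Y^2$.
\end{proof}

To apply this theorem we need objects with positive indicators. For $U\in\Irr(\cZ)$, let $t_U(Y)$ be the trace of $[Y]$ on the vector space $\Hom(U,L)$. The following is a routine consequence of Galois symmetry.

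\begin{lemma}\label{lem:V}
Let $n$ be coprime to $N$. There is a simple object $V\in\cZ$ of dimension $D/\sigma_n(D)$ such that for all $Y\in\cC$
\begin{equation}\label{eq:V}
\nu_n(Y)=\sum_{U\in\Irr(\cZ)}\sigma_n\Big(\frac{d_U}{D}\Big)\,t_U(Y)=\langle FV,Y\rangle .
\end{equation}
The space $\Hom(V,L)$ is one dimensional, and $[Y]$ acts on it by $\sigma_n(d_Y)$.
\end{lemma}
\begin{proof}
For $Z\in\Irr(\cZ)$, a loop coloured by $F\overline Z$ can be slid across a morphism $FU\to\one$ using its own half-braiding. It then encircles the $U$ strand, so $[F\overline Z]$ acts on $\Hom(U,L)$ by $S_{ZU}/S_{\one U}$. (The opposite orientation convention exchanges $Z$ and $\overline Z$, which affects nothing below.) Lemma~\ref{lem:conv} now gives
\begin{equation}\label{eq:mult}
\langle FZ,Y\rangle=\frac1D\Tr\big([Y][F\overline Z]\big)=\sum_US_{ZU}\,t_U(Y).
\end{equation}

Choose $V$ with $S_{VU}=\pm\sigma_n(S_{\one U})$ for all $U$. This row of $S$ is real, so inverting Equation~\eqref{eq:mult} gives
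\[ t_V(Y)=\sum_ZS_{VZ}\langle FZ,Y\rangle=\pm\sigma_n(d_Y). \]
As $t_V(\one)=\langle V,L\rangle\geq0$, the sign is positive and $\langle V,L\rangle=1$. Also $d_V=DS_{V\one}=D/\sigma_n(D)$.

Equations~\eqref{eq:NS} and~\eqref{eq:mult} give $\nu_n(Y)=\sum_U(ST^nS)_{\one U}\,t_U(Y)$. Only summands $U$ of $L$ contribute, and these have $\theta_U=1$. For such $U$, Equation~\eqref{eq:galois} gives $(ST^nS)_{\one U}=\sigma_n(S_{\one U})=S_{VU}$. Both equalities in \eqref{eq:V} follow.
\end{proof}

In particular $\nu_n(Y)$ is a non-negative integer when $n$ is coprime to $N$. We next show that irrational dimensions force some of these integers to be non-zero.

\begin{lemma}\label{lem:seed}
Let $n$ be coprime to $N$.
\begin{enumerate}
\item[(i)] If $\one\oplus Y$ is a connected separable algebra in $\cC$ of dimension $q$, and $\sigma_n(q)\neq q$, then $\nu_n(Y)\geq1$.
\item[(ii)] Let $\cB\subseteq\cA$ be fusion subcategories of $\cC$, and let $P$ be the sum of the simple objects of $\cA$ that are not in $\cB$. If $\sigma_n$ moves $[\cA:\cB]$, then $\nu_n(P)\geq1$.
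\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\cM$ be the category of modules over the algebra. Then $\one\oplus Y\cong X\otimes\overline X$ for a simple object $X\in\cE_{12}$ with $d_X^2=q$. Take $V$ as in Lemma~\ref{lem:V}, let $\xi$ span $\Hom(F_1V,\one_1)$, and put $\xi':=[\overline X]\xi$. We have $[X]\xi'=\sigma_n(q)\xi$, so $\xi'\neq0$.

Suppose that $\nu_n(Y)=0$. By Equation~\eqref{eq:V}, the space
\[ \Hom(F_1V\otimes X,X)\cong\Hom(FV,\one\oplus Y) \]
is then one dimensional. So there is a scalar $b$ with
\[ (\id_X\otimes\xi')\,c=b\,(\xi\otimes\id_X). \]
Closing the $X$ strand on the right gives $[X]\xi'=b\,d_X\xi$, and so $\sigma_n(q)=b\,d_X$. Composing with $c^{-1}$ and closing the $X$ strand on the left gives $d_X\xi'=b[\overline X]\xi=b\,\xi'$, and so $b=d_X$. Hence $\sigma_n(q)=q$, a contradiction.

(ii) Indicators can be computed in any fusion subcategory containing the object. In particular $\nu_N=d$ on $\cA$, and the positivity of the terms in Equation~\eqref{eq:NS} shows that the exponent of $\cA$ divides $N$. Applying Lemma~\ref{lem:V} to $\cA$ gives
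\[ \sum_{A\in\Irr(\cA)}d_A\,\nu_n(A)=\frac{\dim(\cA)}{\sigma_n(\dim(\cA))}, \]
and likewise for $\cB$. If $\nu_n(P)=0$ then the two sums agree, which says that $\sigma_n$ fixes $[\cA:\cB]$.
\end{proof}

It remains to show that positivity of $\nu_n$ is inherited by tensor products. This has to use the finiteness of $\cC$. In $\operatorname{Fib}*\operatorname{Fib}$ both generators have $\nu_n=1$ whenever $n\equiv\pm2\pmod5$, and yet every indicator of their product is zero.

\section{Galois twists of Lagrangian algebras}\label{sec:twist}

In this section we prove Theorem~\ref{thm:fixed}. We start with an outline.

Theorem~\ref{thm:GT} lets us change the associator and braiding of $\cZ$, while keeping its objects, morphisms, and tensor product. A commutative product does not notice the change, and neither does a cocommutative coproduct. However the passage from one to the other uses duality, and this does change. So we carry the product of $L$ to the twisted category, transpose it there, and carry the resulting coproduct back. This gives a second Lagrangian algebra in $\cZ$ on the same object $L$. The identity map between the two algebras then singles out a simple object $W$ in the corresponding module category.

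The twisting construction is due to Drinfeld \cite{Dr}. Its effect on duality morphisms appears in \cite{KT}, and a connection with the Galois symmetry of modular data is suggested in \cite[Section 4.4]{JF}.

Fix $n$ coprime to $N$. Extend $\sigma_n$ to $\sigma\in\Gal(\overline{\mathbb{Q}}/\mathbb{Q})$, and take $(\lambda,f)$ as in Theorem~\ref{thm:GT}.

We first need profinite braids to act in $\cZ$. By Ocneanu rigidity \cite{ENO} we can choose bases in which the finitely many associator and braiding matrices of $\cZ$ have entries in a number field. For all but finitely many primes $p$, these matrices and their inverses are integral at every place over $p$. Fix such a prime, and an isomorphism of fields $\mathbb{C}\cong\overline{\mathbb{Q}}_p$. For simple objects $U,X_1,\dots,X_m$, the pure braid group then acts on $\Hom(U,X_1\otimes\cdots\otimes X_m)$ by invertible matrices over the ring of integers of a finite extension of $\mathbb{Q}_p$. Such matrices form a profinite group, so the action extends continuously to the profinite completion. By semisimplicity and naturality the same holds for arbitrary objects, and for the full braid group when the $X_i$ are equal.

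\begin{dfn}
We write $\cZ^\sigma$ for the braided monoidal category with the same underlying linear category, tensor functor, and unit constraints as $\cZ$, and with the associator and braiding of Theorem~\ref{thm:GT}(b).
\end{dfn}

The unit constraints can be kept because $f(x,1)=f(1,y)=1$.

\begin{lemma}\label{lem:dims}
The category $\cZ^\sigma$ is a ribbon fusion category with twist $\theta^\lambda$. The dimension of a simple object $X$ in $\cZ^\sigma$ is $\sigma(d_X)$.
\end{lemma}
\begin{proof}
Etingof and Penneys \cite{EP} prove that a semisimple braided category which is weakly rigid and of moderate growth is rigid. For a semisimple category both hypotheses depend only on the based Grothendieck ring. As $\cZ^\sigma$ shares this ring with $\cZ$, it is a fusion category.

The double braiding of $\cZ^\sigma$ is the $\lambda$-th power of that of $\cZ$, so $\theta^\lambda$ satisfies the balancing axiom. It takes equal values on dual simple objects, and so it is a ribbon structure.

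Let $m\geq2$ be a common multiple of the Frobenius--Schur exponents of $\cZ$ and $\cZ^\sigma$. Let $\rho$ be the action of $\widehat B_m$ on $\Hom(\one,X^{\otimes m})$ in $\cZ$, and put $\delta:=s_{m-1}\cdots s_1$. The rotation operator in $\cZ$ is $R=\theta_X\rho(\delta)$. It satisfies $R^m=\id$ and has trace $d_X$.

Bracket $X^{\otimes m}$ from the left. To apply $s_i$ in $\cZ^\sigma$ we use the associator on $(X^{\otimes(i-1)},X,X)$, then the braiding, and then the inverse associator. So the braid group acts by $\rho\circ g_m$, and the rotation operator in $\cZ^\sigma$ is $\theta_X^\lambda\,\rho(g_m(\delta))$.

Up to conjugacy, $\delta$ is the image of a generator of $\pi_1(\mathbb{G}_m)$ under the map $t\mapsto z^m-t$ to the variety of squarefree polynomials. This map is defined over $\mathbb{Q}$, and $\sigma$ acts on the geometric fundamental group of $\mathbb{G}_m$ by the power $\lambda$. By Theorem~\ref{thm:GT}(c), the element $g_m(\delta)$ is therefore conjugate to $\delta^\lambda$ in $\widehat B_m$.

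Hence the dimension of $X$ in $\cZ^\sigma$, which is its $m$-th indicator there, is the trace of $R^\lambda$. The eigenvalues of $R$ are roots of unity, so this trace is $\sigma(d_X)$.
\end{proof}

We now build the second Lagrangian algebra. Write $\mu,\eta,\epsilon,\beta,\gamma$ for the structure maps of $L$ in $\cZ$. Let $u\in\End(L)$ be the automorphism that acts on the $U$-isotypic component by $\sigma(d_U)/d_U$.

\begin{lemma}\label{lem:second}
There is a Lagrangian algebra $L'$ in $\cZ$, with underlying object $L$, such that the identity map $\iota:L'\to L$ spans an ideal of the convolution algebra $\Hom(L',L)$, and satisfies $\iota\,\iota^t=u$.
\end{lemma}
\begin{proof}
Let $\widehat F_2$ act on $L^{\otimes3}$ by $x=c_{L,L}^2\otimes\id$ and $y=\id\otimes c_{L,L}^2$. The associator of $\cZ^\sigma$ on $L^{\otimes3}$ is then $f$, and its braiding on $L^{\otimes2}$ is $c_{L,L}^\lambda$.

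\medskip\noindent\textbf{Step 1: Moving the product to $\cZ^\sigma$.}

As $L$ is commutative and associative in $\cZ$, the morphism $\mu(\mu\otimes\id)=\mu(\id\otimes\mu)$ is unchanged by precomposing with $x$ or $y$. By continuity it is unchanged by $f$. Similarly $\mu c_{L,L}^\lambda=\mu$. So $(L,\mu,\eta)$ is a commutative algebra in $\cZ^\sigma$, and its twist there is trivial.

The pairing $\beta$ is non-degenerate exactly when it does not vanish on $K\otimes L$ for any non-zero subobject $K\subseteq L$. This condition does not involve the associator, so $\beta$ is non-degenerate in $\cZ^\sigma$. Let $\Delta'$ be the coproduct obtained by transposing $\mu$ in $\cZ^\sigma$, and put $\gamma':=\Delta'\eta$.

\medskip\noindent\textbf{Step 2: Comparing the copairings.}

There is a unique $v\in\End(L)$ with $\gamma'=(v\otimes\id)\gamma$. By Equation~\eqref{eq:trace}, applied in both categories, the trace in $\cZ^\sigma$ of any $\phi\in\End(L)$ is
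\[ \beta(\phi\otimes\id)\gamma'=\beta(\phi v\otimes\id)\gamma=\Tr(\phi v), \]
where $\Tr$ is the trace in $\cZ$. By Lemma~\ref{lem:dims} this trace also equals $\Tr(\phi u)$. Hence $v=u$, that is
\begin{equation}\label{eq:copair}
\gamma'=(u\otimes\id)\gamma .
\end{equation}

\medskip\noindent\textbf{Step 3: Moving the coproduct back to $\cZ$.}

Cocommutativity in $\cZ^\sigma$ says that $c_{L,L}^\lambda\Delta'=\Delta'$. As $\lambda$ is a unit of $\widehat{\mathbb{Z}}$, we get $c_{L,L}\Delta'=\Delta'$.

Put $e:=(\Delta'\otimes\id)\Delta'$ and $e':=(\id\otimes\Delta')\Delta'$. Then $xe=e$ and $ye'=e'$, and coassociativity in $\cZ^\sigma$ says that $fe=e'$. So $e$ is fixed by $x^\lambda$ and by $f^{-1}y^\lambda f$. These elements topologically generate $\widehat F_2$ by Theorem~\ref{thm:GT}(a). Therefore $e=fe=e'$, and $(L,\Delta',\epsilon)$ is a cocommutative coalgebra in $\cZ$.

By Equation~\eqref{eq:copair}, the copairing $\gamma'$ is non-degenerate in $\cZ$. Hence $\Delta'$ is the coproduct of a commutative Frobenius algebra $L'$ in $\cZ$. This algebra is connected and has dimension $D\neq0$. So it is separable, and therefore Lagrangian.

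\medskip\noindent\textbf{Step 4: The identity map.}

For $\phi\in\Hom(L',L)$ we have $\phi*\iota=\mu(\phi\otimes\id)\Delta'$. No associator occurs in this expression, so we may read it in $\cZ^\sigma$. There it is a composite of right module maps for the algebra $(L,\mu)$, and hence a scalar. Thus $\iota$ spans an ideal.

Both $\gamma$ and $\gamma'$ are fixed by $c_{L,L}$. Applying $c_{L,L}$ to Equation~\eqref{eq:copair} gives $\gamma'=(\id\otimes u)\gamma$. This says that $\iota^t=u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\cM$ be the module category corresponding to $L'$, and identify the algebra $L'$ with $L_2$. By Lemmas~\ref{lem:second} and~\ref{lem:conv} there is a simple object $W\in\cM$ and a non-zero scalar $\kappa$ with $[W]=\kappa\iota$. Hence
\[ [W\otimes\overline W]=[W][W]^t=\kappa^2u . \]
Using Lemma~\ref{lem:conv} again, and then Equation~\eqref{eq:V}, we find that for all $Y\in\cC$
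\begin{align*}
\langle W,Y\otimes W\rangle&=\langle\one,Y\otimes W\otimes\overline W\rangle=\frac{\kappa^2}{D}\Tr([Y]u)\\
&=\frac{\kappa^2}{D}\sum_U\sigma(d_U)\,t_U(Y)=\frac{\kappa^2\sigma(D)}{D}\,\nu_n(Y).
\end{align*}
Setting $Y=\one$ shows that the constant is $1$.

Finally, $Y'\otimes W$ contains $\nu_n(Y')$ copies of $W$. After tensoring with $Y$, each of these yields $\nu_n(Y)$ copies of $W$. Hence $\nu_n(Y\otimes Y')\geq\nu_n(Y)\nu_n(Y')$.
\end{proof}

\section{The main results}\label{sec:results}

We now combine the last two sections. Dimensions of objects are algebraic integers, and so are indices of fusion subcategories \cite[Proposition 8.15]{ENO}. If such a number is not an integer then it is irrational, and its stabiliser in $\Gal(\mathbb{Q}(\zeta_N)/\mathbb{Q})$ is a proper subgroup. It is therefore moved by $\sigma_n$ for at least half of all $n\in(\mathbb{Z}/N)^\times$.

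\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $q$ is not an integer, and put $Y:=Y_1\otimes\cdots\otimes Y_k$. Whenever $\sigma_n(q)\neq q$, Lemma~\ref{lem:seed}(i) and Theorem~\ref{thm:fixed} give
\[ \nu_n(Y)\geq\nu_n(Y_1)\cdots\nu_n(Y_k)\geq1 . \]
For the other $n\in(\mathbb{Z}/N)^\times$ we have $\nu_n(Y)\geq0$. So the average is at least $\frac12$, and Theorem~\ref{thm:order} applies with $d_Y=(q-1)^k$.

Now let $q\geq2$ be an integer, and let $k\geq2$ and $J\geq1$. The free product of $k$ copies of $\mathbb{Z}/q$ is residually finite. So it has a finite quotient $G$ in which every non-empty reduced word of length at most $kJ$ is non-trivial. The group algebras of the $k$ cyclic factors are connected separable algebras of dimension $q$ in $\operatorname{Vec}(G)$. For $j\leq J$ the simple summands of $(Y_1\otimes\cdots\otimes Y_k)^{\otimes j}$ are given by reduced words of length $kj$. Hence the order exceeds $J$.
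\end{proof}

\begin{rmk}
The proof also gives a statement in which no dimension bound appears. If $n$ is coprime to $N$, and $\sigma_n$ moves the dimension of each algebra $\one\oplus Y_i$, then $(Y_1\otimes\cdots\otimes Y_k)^{\otimes n}$ contains the unit. Here the dimensions need not be equal.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:amalgam}]
Note that $d_{P_i}\leq\dim(\cA_i)$. Part (ii) then follows exactly as above, with Lemma~\ref{lem:seed}(ii) in place of Lemma~\ref{lem:seed}(i).

For part (i), choose a simple summand $X$ of $P_2$, and put
\[ Y:=P_1\otimes X\otimes P_1\otimes\overline X. \]
Suppose that $\sigma_n$ moves $[\cA_1:\cB]$, so that $\nu_n(P_1)\geq1$. The object $V$ of Lemma~\ref{lem:V} is central, and therefore
\[ \nu_n(X\otimes P_1\otimes\overline X)=\langle FV,P_1\otimes\overline X\otimes X\rangle\geq\langle FV,P_1\rangle\geq1 . \]
Theorem~\ref{thm:fixed} gives $\nu_n(Y)\geq1$ for all such $n$. As $d_Y\leq\dim(\cA_1)^2\dim(\cA_2)$, Theorem~\ref{thm:order} gives $\ord(Y)\leq336\dim(\cA_1)^4\dim(\cA_2)^2$. Finally $Y$ is a summand of $(P_1\otimes P_2)^{\otimes2}$, so $\ord(P_1\otimes P_2)\leq2\ord(Y)$.
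\end{proof}

We close with the consequences for infinite categories. The following notion of limit refers only to fusion rules, and it does not require the approximating categories to be quotients.

\begin{dfn}
A semisimple rigid tensor category $\cL$ is a \emph{limit of pseudo-unitary fusion categories} if the following holds. For every finite set $\Sigma\subseteq\Irr(\cL)$ containing $\one$, there is a pseudo-unitary fusion category $\cC$ and an injection $\Sigma\to\Irr(\cC)$. This injection preserves $\one$, and preserves the decomposition of $X\otimes X'$ whenever $X$, $X'$, and all simple summands of $X\otimes X'$ lie in $\Sigma$.
\end{dfn}

\begin{cor}\label{cor:limits}
In each of the following cases, $\cL$ is not a limit of pseudo-unitary fusion categories.
\begin{enumerate}
\item[(i)] There are fusion subcategories $\cB\subsetneq\cA_1,\cA_2$ of $\cL$, with $[\cA_1:\cB]$ not an integer, such that $\cA_1$ and $\cA_2$ are free over $\cB$. That is, no non-empty alternating word in simple objects of $\cA_1$ and $\cA_2$ outside $\cB$ contains $\one$.
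\item[(ii)] The set $\Irr(\cL)$ is partitioned into non-empty cells $\Sigma_w$, indexed by an infinite irreducible Coxeter group with simple reflections $r_1,\dots,r_k$, with two properties. Products of objects of $\Sigma_v$ and $\Sigma_w$ have all their summands in $\Sigma_{vw}$ when $\ell(vw)=\ell(v)+\ell(w)$. The sets $\Sigma_e$ and $\Sigma_e\cup\Sigma_{r_i}$ span fusion subcategories $\cB$ and $\cA_i$, whose indices $[\cA_i:\cB]$ all equal the same non-integer.
\end{enumerate}
\end{cor}
\begin{proof}
Define $P_i$ as in Theorem~\ref{thm:amalgam}. In case (i) no positive power of $P:=P_1\otimes P_2$ contains $\one$. In case (ii) the same is true of $P:=P_1\otimes\cdots\otimes P_k$, because the word $(r_1\cdots r_k)^j$ is reduced for every $j$ \cite{Sp}.

Let $J$ be the integer part of the relevant bound in Theorem~\ref{thm:amalgam}, computed with Frobenius--Perron dimensions. Let $\Sigma$ consist of the simple objects of the $\cA_i$, together with the simple summands of all initial segments of the word $P^{\otimes J}$. A fusion category approximating $\cL$ on $\Sigma$ would have subcategories with the fusion rules, and hence the dimensions, of $\cB$ and the $\cA_i$. In this category we would have $\ord(P)>J$, contradicting Theorem~\ref{thm:amalgam}.
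\end{proof}

\end{document}
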